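\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cly}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\Eb{\mathbb{E}}
\def\Tr{\mathbf{T}}
\def\d{\mathrm{d}}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\begin{document}

\title{Monotonicity of the speed of biased random walks on Galton-Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the speed of the $\lambda$-biased random walk on a supercritical Galton-Watson tree without leaves has a continuous and strictly negative derivative throughout the transient regime. The offspring distribution is only assumed to have finite mean. This settles the monotonicity conjecture of Lyons, Pemantle and Peres. The proof studies the moments of a M\"obius transform of the escape probability.
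\end{abstract}

\blfootnote{2020 {\it Mathematics Subject Classification}. 60J80, 60K37, 60E15.}
\blfootnote{{\it Key words and phrases}. Galton-Watson tree, biased random walks, speed, monotonicity.}

\section{Introduction}\label{s:int}

This paper concerns the dependence on the bias of the speed of a biased random walk on a Galton-Watson tree. We show that, when the tree has no leaves, a stronger pull towards the root always slows the walk down.

We begin with the model. Let $\Tr$ be a GW-tree with root $e$ whose offspring distribution $\{p_k\}_{k\geq0}$ has mean $\mu\in(1,\infty)$. From a vertex $x\neq e$ with $\nu(x)$ children, the $\lambda$-biased random walk $(Z_n)_{n\geq0}$ moves to the parent of $x$ with probability $\lambda/(\lambda+\nu(x))$ and to each child with probability $1/(\lambda+\nu(x))$. From $e$ it moves to a uniformly chosen child. Let $\lambda_c\in[0,1)$ be the derivative of the offspring generating function at the extinction probability. On the event of survival, the walk is transient for $\lambda<\mu$ \cite{L}. For $\lambda\in(\lambda_c,\mu)$, the distance from $e$ to $Z_n$ divided by $n$ converges a.s.\ to a constant $\upsilon_\lambda>0$, the \emph{speed} \cite{LPP1}. If $p_0=0$, the speed exists and is positive on all of $(0,\mu)$.

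Bowditch and Tokushige \cite{BT1} proved that $\upsilon_\lambda$ is differentiable on $(\lambda_c^{1/2},\mu)$ when the offspring distribution has an exponential moment. They identified the derivative as the covariance of a Gaussian pair, an expression which does not reveal its sign. Lyons, Pemantle and Peres \cite{LPP1,LPP2} conjectured that the speed is decreasing whenever $p_0=0$. Our main result confirms this.

\begin{thm}\label{t:main}
Suppose that $p_0=0$. Then $\lambda\mapsto\upsilon_\lambda$ is continuously differentiable on $(0,\mu)$, and $\upsilon'_\lambda<0$ for every $\lambda\in(0,\mu)$.
\end{thm}

With leaves the speed is not monotone, since it vanishes at both ends of the ballistic regime. A part of the argument nevertheless applies.

\begin{thm}\label{t:leaves}
For any value of $p_0$, the function $\lambda\mapsto\upsilon_\lambda$ is continuously differentiable on $(1,\mu)$, and $\upsilon'_\lambda<0$ whenever $2+\sqrt2\leq\lambda<\mu$.
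\end{thm}

For $p_0=0$, monotonicity was proved for $\lambda\leq1/1160$ in \cite{BFS} and for $\lambda\leq1/2$ in the note \cite{A2}. It was proved for $\lambda\leq m_1/(1+\sqrt{1-1/m_1})$ in \cite{SWX}, where $m_1\geq2$ is the minimal number of children. A computer-assisted argument in \cite{MK} covers a larger interval for the uniform law on $\{2,3\}$, and \cite{N} treats examples in which vertices may have infinitely many children. The derivative at $\lambda=\mu$ is given by the Einstein relation of \cite{BHOZ}. Analyticity on $(\lambda_c,\mu)$ is stated in \cite{BT2}; we do not use this, and prove the regularity that we need directly.

The closest result to ours is due to Schwarzfischer \cite{S}, who proves Theorem \ref{t:main} when $m_1\geq4$. He remarks that his technique extends to $m_1\geq2$ but does not appear to suffice when $p_1>0$. Lemma \ref{l:con} below is a two-parameter form of a symmetry which appears in \cite{S}, and so does the resulting identity \eqref{e:ID0}.

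The proof rests on \emph{A\"id\'ekon's formula} for the speed \cite{A1}, on the identity just mentioned, and on an \emph{ageing property} of the escape probability. For $\lambda>1$ we write the speed in terms of the moments $a_n$ of a M\"obius transform of the escape probability. The derivative then becomes a series, whose terms are all nonnegative unless one explicit inequality holds. The remaining case is the difficult one. It contains trees made of long unary paths joined at vertices of very large degree, with $\lambda$ close to $1$, where the speed barely depends on the bias. To handle it we show that the length of the path that is electrically equivalent to the tree satisfies an inequality of ``new better than used'' type (see \cite{BP} for this notion). We combine this with a summation identity modelled on the telescoping proof of the inequality $(\psi')^2+\psi''>0$ for the digamma function (see \cite{Al}).

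Section \ref{s:esc} collects facts on escape probabilities and proves differentiability. In Section \ref{s:sign} we prove both theorems, assuming Proposition \ref{p:hard}, which deals with the difficult case. Section \ref{s:mom} establishes the ageing property and the moment bounds that follow from it, and Section \ref{s:hard} proves Proposition \ref{p:hard}.

\section{Escape probabilities of Galton-Watson trees}\label{s:esc}

Throughout, $\Tr$ is not conditioned to survive. We put $I=(0,\mu)$ if $p_0=0$ and $I=(1,\mu)$ otherwise, and we write $\delta=\lambda-1$. Let $\nu=\nu(e)$, let $\Tr_1,\dots,\Tr_\nu$ be the subtrees rooted at the children of $e$, and let $\Tr_0$ be an independent copy of $\Tr$. For a function $X$ of $\Tr$, we write $X_i$ for the same function of $\Tr_i$. A prime on a function of the tree means that it is evaluated at a second bias $\lambda'$.

Attach a parent $e^*$ to $e$. Let $\beta$ be the quenched probability that the walk started at $e$ never visits $e^*$, and let $u=1-\beta$. Then
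\begin{equation}\label{e:rec}
\beta=\frac{S}{\lambda+S},\qquad S:=\sum_{i=1}^\nu\beta_i .
\end{equation}
We recall some standard facts. The variable $\beta$ is nonincreasing in $\lambda$, and for $\lambda<\mu$ it is a.s.\ positive on survival. It is the decreasing limit of the variables $\beta^{(n)}$ obtained by iterating \eqref{e:rec} from $\beta^{(0)}=1$. If $p_0=0$ then $u\leq\lambda$, by comparison with the walk on a half-line.

Define
\[
\tilde D:=\delta+\beta_0+S,\qquad D:=\lambda-uu_0=u\tilde D .
\]
Theorem 1.1 of \cite{A1} states that, for $\lambda\in(\lambda_c,\mu)$,
\begin{equation}\label{e:aid}
\upsilon_\lambda=\Eb\bigl[(\nu-\lambda)\beta_0/\tilde D\bigr]\Big/\Eb\bigl[(\nu+\lambda)\beta_0/\tilde D\bigr].
\end{equation}
By exchangeability, $\Eb[\nu\beta_0/\tilde D]=\Eb[S/\tilde D]=\lambda\Eb[\beta/D]$. Since $\Eb[\beta_0/\tilde D]=\Eb[u\beta_0/D]$, we obtain the symmetric form (see \cite{R,S})
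\begin{equation}\label{e:sym}
\upsilon_\lambda=\Eb[\beta\beta_0/D]\big/\Eb[(1-uu_0)/D].
\end{equation}

\begin{lem}\label{l:neg}
Let $J\subset I$ be a compact interval. There is a function $W$ of the tree with $\Eb[W^2]<\infty$ such that $1/D\leq\min(W,W_0)$ for all $\lambda\in J$. If $p_0=0$ and $\lambda\le1$, then $\Eb[\beta^{-2}]<\infty$.
\end{lem}
\begin{proof}
For $\lambda>1$ we have $D\geq\delta$, which suffices when $p_0>0$. Let $p_0=0$ and choose $\lambda_1>1$ with $\lambda_1\|1/\nu\|_2<1$. By convexity $1/S\leq\nu^{-2}\sum_i1/\beta_i$, so at bias $\lambda_1$ the recursion gives
\[
\|1/\beta^{(n+1)}\|_2\leq1+\lambda_1\|1/\nu\|_2\,\|1/\beta^{(n)}\|_2 .
\]
Hence $1/\beta$ is square integrable at $\lambda_1$, and it dominates $1/\beta$ at every smaller bias. It remains to note that $D\geq(\lambda\wedge1)\max(\beta,\beta_0)$.
\end{proof}

\begin{lem}\label{l:con}
Let $J\subset I$ be a compact interval and $\lambda,\lambda'\in J$. Let $X,F\geq0$ be integrable functions of the tree with $X\leq\frac{uu'}{\lambda}\sum_{i=1}^\nu X_i+F$. Then
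\begin{equation}\label{e:con}
\Eb\Bigl[\frac{X\beta_0\beta_0'}{DD'}\Bigr]\leq\Eb\Bigl[\frac{F\beta_0}{DD'}\Bigr],
\end{equation}
with equality if the hypothesis is an equality. In particular $\Eb[X]\leq C_J\Eb[F]$, where $C_J$ does not depend on $\lambda,\lambda',X,F$.
\end{lem}
\begin{proof}
Given $\nu$, the trees $\Tr_0,\dots,\Tr_\nu$ are exchangeable, and $\tilde D,\tilde D'$ are symmetric functions of them. Therefore
\[
\Eb\Bigl[\frac{uu'\beta_0\sum_iX_i}{\lambda DD'}\Bigr]
=\Eb\Bigl[\frac{\beta_0\sum_iX_i}{\lambda\tilde D\tilde D'}\Bigr]
=\Eb\Bigl[\frac{SX_0}{\lambda\tilde D\tilde D'}\Bigr]
=\Eb\Bigl[\frac{\beta u'X_0}{DD'}\Bigr]
=\Eb\Bigl[\frac{\beta_0u_0'X}{DD'}\Bigr],
\]
which is finite by Lemma \ref{l:neg}. Multiply the hypothesis by $\beta_0/(DD')$, take expectations and subtract this quantity to get \eqref{e:con}. The last claim follows from $\mu^{-2}\leq1/(DD')\leq W_0^2$ and the positivity of $\Eb[\beta_0^2]$ at the right endpoint of $J$.
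\end{proof}

\begin{prp}\label{p:diff}
The map $\lambda\mapsto\beta$ is continuously differentiable from $I$ to $L^1$. The variable $\ell:=-\d\beta/\d\lambda\geq0$ satisfies
\begin{equation}\label{e:ID0}
\ell=\frac{u^2}{\lambda}\sum_{i=1}^\nu\ell_i+\frac{u\beta}{\lambda}
\qquad\text{and}\qquad
\Eb\Bigl[\frac{\ell\beta_0^2}{D^2}\Bigr]=\Eb\Bigl[\frac{u\beta\beta_0}{\lambda D^2}\Bigr].
\end{equation}
Moreover, $\upsilon_\lambda$ is continuously differentiable on $I$. With $\Phi:=(\beta\beta_0-\upsilon_\lambda(1-uu_0))/D$,
\begin{equation}\label{e:der}
-\upsilon_\lambda'\,\Eb\Bigl[\frac{1-uu_0}{D}\Bigr]
=2\,\Eb\Bigl[\ell\,\frac{\beta_0(\lambda-u_0)-\upsilon_\lambda\delta u_0}{D^2}\Bigr]+\Eb\Bigl[\frac{\Phi}{D}\Bigr].
\end{equation}
\end{prp}
\begin{proof}
Iterate the first equation of \eqref{e:ID0} starting from $0$. The iterates increase and are integrable, and by Lemma \ref{l:con} their means are bounded. Their limit $\ell$ solves this equation, and Lemma \ref{l:con} with $\lambda'=\lambda$ gives the second one.

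For $\lambda'\neq\lambda$, the bounded variable $X=(\beta-\beta')/(\lambda'-\lambda)\geq0$ satisfies $X=\frac{uu'}\lambda\sum_iX_i+\frac{u\beta'}\lambda$. Lemma \ref{l:con} shows that $\Eb[X]$ is locally bounded, so $\beta'\to\beta$ in $L^1$ as $\lambda'\to\lambda$. Next,
\[
|X-\ell|\leq\frac{uu'}\lambda\sum_i|X_i-\ell_i|+\frac{|\beta-\beta'|}{\lambda}\Bigl(1+\sum_i\ell_i\Bigr).
\]
Lemma \ref{l:con} and dominated convergence give $X\to\ell$ in $L^1$. In the same way $|\ell'-\ell|\leq\frac{u'^2}{\lambda'}\sum_i|\ell_i'-\ell_i|+F$ with $\Eb[F]\to0$, so $\ell$ is continuous in $L^1$.

The difference quotients of the two integrands in \eqref{e:sym} are linear combinations of $X/(DD')$, $X_0/(DD')$ and $1/(DD')$ with bounded coefficients. These three terms are at most $XW_0^2$, $X_0W^2$ and $W^2$. We may therefore differentiate under the expectation, and the derivatives are continuous. Differentiating $\Eb[\Phi]=0$ gives \eqref{e:der}.
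\end{proof}

\section{The sign of the derivative of the speed}\label{s:sign}

\subsection{Biases at most one}

\begin{prp}\label{p:small}
If $p_0=0$ and $\lambda\in(0,1]$, then $\upsilon'_\lambda<0$.
\end{prp}
\begin{proof}
Since $\nu\geq\lambda$,
\[
\frac{u^2}\lambda\sum_i\frac{u_i}{2\lambda}+\frac{u\beta}\lambda=\frac u{2\lambda}\cdot\frac{\nu+S}{\lambda+S}\geq\frac u{2\lambda}.
\]
Lemma \ref{l:con} with $X=(\frac u{2\lambda}-\ell)_+$ and $F=0$ gives $\ell\geq u/(2\lambda)$. The coefficient of $\ell$ in \eqref{e:der} is nonnegative, because $\delta\leq0$ and $u_0\leq\lambda$. Replacing $\ell$ by $u/(2\lambda)$ turns the right side of \eqref{e:der} into $\lambda^{-1}\Eb[(\beta_0-\upsilon_\lambda)/D]$. By \eqref{e:sym}, this equals $\lambda^{-1}\Eb[(\beta_0-\upsilon_\lambda u_0)/\tilde D]$. In view of \eqref{e:aid}, it suffices to prove that
\begin{equation}\label{e:goal}
\frac{\Eb[\beta_0/\tilde D]}{\Eb[1/\tilde D]}>\frac{\upsilon_\lambda}{1+\upsilon_\lambda}=\frac12\Bigl(1-\frac\lambda K\Bigr),
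\qquad K:=\frac{\Eb[\nu\beta_0/\tilde D]}{\Eb[\beta_0/\tilde D]}.
\end{equation}
Let $s=\sqrt\lambda$ and $h=\Eb[1/\nu]<1$. We show that $1-sh$ lies between the two sides.

By exchangeability, $(k+1)\Eb[\beta_0/\tilde D\,|\,\nu=k]=\Eb[1-\delta/\tilde D\,|\,\nu=k]$, which is nonincreasing in $k$. Chebyshev's association inequality gives $K\leq\Eb[\frac\nu{\nu+1}]/\Eb[\frac1{\nu+1}]$. Hence $1-1/K\leq2\Eb[\frac{\nu-1}{\nu+1}]<2(1-h)$. The right side of \eqref{e:goal} is thus less than
\[
\tfrac12(1+s^2-2s^2h)=1-sh-\tfrac12(1-s)(1+s-2sh)\leq1-sh .
\]

Now put $\beta^*=\beta-(1-s)>0$. The variable $1/\beta^*$ is bounded if $\lambda<1$ and integrable if $\lambda=1$. By \eqref{e:rec},
\[
\frac1{\beta^*}=\frac1s+\frac1{S-s(1-s)}\leq\frac1s+\frac1{\sum_{i=1}^\nu\beta_i^*},
\]
so $H:=1/\Eb[1/\beta^*]\geq s(1-h)$. Given $\nu=k$, let $M$ be the average of $\beta_0^*,\dots,\beta_k^*$. Then $\tilde D=(1-s)(k-s)+(k+1)M$, so $M/\tilde D$ is nondecreasing in $M$. Also $\Eb[1-H/M\,|\,\nu=k]\geq0$ by convexity. Therefore
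\[
\Eb\bigl[(\beta_0^*-H)/\tilde D\,\big|\,\nu=k\bigr]=\Eb\bigl[(1-H/M)\,M/\tilde D\,\big|\,\nu=k\bigr]\geq0 .
\]
The left side of \eqref{e:goal} is thus at least $1-s+H\geq1-sh$.
\end{proof}

\subsection{The moment expansion}

From now on $\lambda\in(1,\mu)$. We write
\[
\kappa=\tfrac12\log\lambda,\quad r=e^{-\kappa},\quad c=\cosh\kappa,\quad\sigma=\sinh\kappa,
\qquad y=\frac S{S+\delta},\quad\xi=ry,\quad a_n=\Eb[\xi^n].
\]
Then $0\leq\xi<r$, $a_0=1$ and
\begin{equation}\label{e:mob}
\beta=\frac{\delta r\xi}{1-r\xi},\qquad u=\frac{1-\xi/r}{1-r\xi},\qquad D=\frac{\delta(1-\xi\xi_0)}{(1-r\xi)(1-r\xi_0)}.
\end{equation}
The subscripts on $a_n$, and on the other deterministic sequences below, do not refer to subtrees. Sums over $n$ or $j$ start at $1$ unless stated otherwise. Set
\[
A=\sum_na_n^2,\quad B=\sum_na_{n-1}a_n,\quad R=\frac BA,\quad a=a_1,\quad\alpha=\frac{a_2}{a_1},\quad\gamma_n=2Ra_n-a_{n-1}-a_{n+1}.
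\]
Note that $R\geq1/r$ and $\alpha\leq r$. Expanding $1/(1-\xi\xi_0)$ gives $\Eb[\beta\beta_0/D]=2\sigma rA$ and $\Eb[\beta u_0/D]=rB-A$. Since $1-uu_0=\beta\beta_0+\beta u_0+u\beta_0$, formula \eqref{e:sym} becomes
\[
1/\upsilon_\lambda=(R-c)/\sigma .
\]
Let a dot denote $-\sigma\,\d/\d\kappa=-(\delta/r)\,\d/\d\lambda$. Then $\frac{\d}{\d\kappa}\frac1{\upsilon_\lambda}=\frac{\Gamma}{\sigma^2A}$, where
\begin{equation}\label{e:Gam}
\Gamma:=R\dot A-\dot B-cB+A=\sum_n\gamma_n\dot a_n-cB+A .
\end{equation}
Termwise differentiation is justified by Proposition \ref{p:diff} and $\xi<r<1$. Our task is to show that $\Gamma>0$.

Let $k=(1-y)^2\sum_i\ell_i\geq0$, so that $\dot\xi=\sigma\xi+y(1-y)+k$. With $k_n=\Eb[k\xi^{n-1}]\geq0$ and $\pi_n=a_n-a_{n+1}/r>0$, we get
\begin{equation}\label{e:adot}
\dot a_n=n(\sigma a_n+\pi_n/r+k_n).
\end{equation}
The two equations in \eqref{e:ID0} give $\Eb[u^2\beta_0^2\sum_i\ell_i/D^2]=\Eb[u\beta u_0\beta_0/D^2]$. After substituting \eqref{e:mob} and expanding $(1-\xi\xi_0)^{-2}$, this is the first of the identities
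\begin{equation}\label{e:ID}
\sum_nna_{n+1}k_n=\sum_nn\pi_n^2,\qquad\sum_na_{n+1}\dot a_n=\sum_nna_n(a_n-ca_{n+1}).
\end{equation}
The second follows from the first and \eqref{e:adot}.

\begin{lem}\label{l:sign}
Let $x_1\in[r,1]$, and let $\varphi$ be concave on $[0,x_1]$ with $\varphi(0)<0\leq\varphi(x_1)$. If $\Eb[\xi^{n-1}\varphi(\xi)]\geq0$ for some $n\geq1$, then the same holds for all larger $n$.
\end{lem}
\begin{proof}
There is $x_0\geq0$ with $(x-x_0)\varphi(x)\geq0$ on $[0,x_1]$. Hence $\Eb[\xi^n\varphi(\xi)]\geq x_0\Eb[\xi^{n-1}\varphi(\xi)]$.
\end{proof}

Consider the condition
\begin{equation}\label{e:F}
\frac{\gamma_1}{a_2}\leq rR-1+(R-r)\alpha,
\qquad\text{equivalently}\qquad
R(2-r\alpha-\alpha^2)\leq\frac1a-r\alpha^2 .
\end{equation}

\begin{prp}\label{p:easy}
If \eqref{e:F} fails, then $\Gamma>0$.
\end{prp}
\begin{proof}
We have
\[
\sigma\sum_nn\gamma_na_n-cB+A=-\sum_nn\pi_n\bigl[(rR-1)a_n+(R-r)a_{n+1}\bigr],
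\]
since both sides equal $2\sigma R\sum_nna_n^2-2\sigma\sum_nna_na_{n+1}-B/r+A$. Combining this with \eqref{e:Gam}, \eqref{e:adot} and \eqref{e:ID}, we find that for every real $\omega$,
\[
\Gamma=\sum_nn\Bigl\{k_n\Eb[\xi^{n-1}\varphi_1(\xi)]+\pi_n\Eb[\xi^{n-1}\varphi_2(\xi)]\Bigr\},
\]
where
\begin{align*}
\varphi_1(x)&=2Rx-1-(1+\omega)x^2,\\
\varphi_2(x)&=\varphi_1(x)/r+\omega x-(rR-1)x-(R-r)x^2 .
\end{align*}
The value $\varphi_2(r)=2(1-r^2)(R-c)$ is positive and does not depend on $\omega$.

Let $\omega_1=\gamma_1/a_2$, which is the value of $\omega$ for which $\Eb[\varphi_1(\xi)]=0$. Let $\omega_2$ be the value for which $\varphi_1(r)=0$. Both exceed $rR-1+(R-r)\alpha\geq0$: the first by assumption, and the second because $\varphi_2(r)>0$ and $\alpha\leq r$. Take $\omega=\min(\omega_1,\omega_2)$. Then $\varphi_1,\varphi_2$ are concave, negative at $0$ and nonnegative at $r$. Moreover $\Eb[\varphi_1(\xi)]\geq0$ and $\Eb[\varphi_2(\xi)]>0$. By Lemma \ref{l:sign}, every term of the series is nonnegative, and the first is positive.
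\end{proof}

The complementary case is the main technical result of the paper. Its proof occupies Sections \ref{s:mom} and \ref{s:hard}.

\begin{prp}\label{p:hard}
If $p_0=0$ and \eqref{e:F} holds, then $\Gamma>0$.
\end{prp}

\subsection{The proof of the monotonicity of the speed}

\begin{proof}[Proof of Theorem \ref{t:main}]
Differentiability is Proposition \ref{p:diff}. The sign is given by Proposition \ref{p:small} for $\lambda\leq1$, and by Propositions \ref{p:easy} and \ref{p:hard} for $\lambda>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:leaves}]
Differentiability is again Proposition \ref{p:diff}. From $a_n\leq ra_{n-1}$ we get $B-A/r\geq a-a^2/r$ and $A\leq a^2/(1-r^2)$. Hence $R\geq1/r+(1-r^2)(1/a-1/r)$. If $\lambda\geq2+\sqrt2$ then $2(1-r^2)^2\geq1$, and so
\[
2R(1-r^2)\geq\frac1a+\frac{1-2r^2}r>\frac1a-r^3 .
\]
The function $x\mapsto R(2-rx-x^2)+rx^2$ is decreasing on $[0,r]$, and $\alpha\leq r$. Thus \eqref{e:F} fails, and Proposition \ref{p:easy} applies.
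\end{proof}

\section{Moment bounds for escape probabilities}\label{s:mom}

In the rest of the paper $p_0=0$ and $\lambda\in(1,\mu)$, so that $y\in(0,1)$ a.s. If $T$ is defined by $y=\lambda^{-T}$, then $\beta$ is the probability of crossing a path of length $T+1$ from its first interior vertex. The next lemma is the ageing property of $T$, and the one after it says that $T$ increases with the bias.

\begin{lem}\label{l:nbu}
For every $s>0$,
\[
\Eb[y^s\log(1/y)]\geq\frac{\log\lambda}{\lambda^s-1}\,\Eb[y^s]\bigl(1-\Eb[y^s]\bigr).
\]
\end{lem}
\begin{proof}
By \eqref{e:mob}, $\beta/\delta=y/(\lambda-y)$. It follows that $y=F(y_1)$, where
\[
F(x)=1-\frac{1-x/\lambda}{1+(Y/\delta)(1-x/\lambda)},\qquad Y=\sum_{i=2}^\nu\beta_i ,
\]
and $Y$ is independent of $y_1$. On $[0,1]$ we have $x/\lambda\leq F(x)\leq1$ and $0\leq F'\leq1/\lambda$. Hence $F(x)/x$ is nonincreasing, that is, $F(zx)\geq zF(x)$ for $z\in[0,1]$.

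Repeating this along the ray of first children gives i.i.d.\ maps $F_1,F_2,\dots$ with $y=F_1\circ\dots\circ F_j(y^{[j]})$. Here $y^{[j]}$ has the law of $y$ and is independent of $F_1,\dots,F_j$. Let $z_0=1$ and $z_j=F_1\circ\dots\circ F_j(1)$. The properties of $F$ give
\[
1\leq z_{j-1}/z_j\leq\lambda,\qquad0\leq z_j-y\leq\lambda^{-j},\qquad y\geq z_j\,y^{[j]} .
\]
By convexity, $\log x/\log\lambda\geq(x^s-1)/(\lambda^s-1)$ for $x\in[1,\lambda]$. Therefore
\[
\Eb[y^s\log(1/y)]=\sum_j\Eb\Bigl[y^s\log\frac{z_{j-1}}{z_j}\Bigr]
\geq\Eb[y^s]\sum_j\Eb\Bigl[z_j^s\log\frac{z_{j-1}}{z_j}\Bigr]
\geq\frac{\Eb[y^s]\log\lambda}{\lambda^s-1}\sum_j\Eb[z_{j-1}^s-z_j^s],
\]
and the last sum is $1-\Eb[y^s]$.
\end{proof}

\begin{lem}\label{l:flow}
If $\lambda'=\lambda^p$ with $p>1$, then $y'\leq y^p$.
\end{lem}
\begin{proof}
With $o(x)=x/(1-x)$, the recursion \eqref{e:rec} reads $o(y)=\sum_io(y_i/\lambda)$. In particular $y_i/\lambda\leq y$. The ratio $o(x^p)/o(x)=(x^{-1}-1)/(x^{-p}-1)$ is increasing on $(0,1)$. So if $y_i'\leq y_i^p$ for all $i$, then
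\[
o(y')\leq\sum_io\bigl((y_i/\lambda)^p\bigr)\leq\frac{o(y^p)}{o(y)}\sum_io(y_i/\lambda)=o(y^p).
\]
The claim follows by induction for the approximations $\beta^{(n)}$, which start from $y=1$, and then in the limit.
\end{proof}

We introduce the notation
\begin{gather*}
t=1-a,\qquad\tau=t/a,\qquad b=B-A,\qquad\hat B=\frac a{1-ar},\qquad d_n=a_n-a_{n+1},\\
h_n=a_{n-1}a_n,\qquad H_n=\sum_{j\leq n}h_j,\qquad B_n=\sum_{j\geq n}h_j,\qquad G_n=\sum_{j\geq n}d_j^2,\qquad L=\sum_na_n^2G_n .
\end{gather*}
A moment sequence is log-convex. Hence $a_{n+1}/a_n\geq a$ for $n\geq0$, and $a_{n+1}/a_n\geq\alpha$ for $n\geq1$.

\begin{cly}\label{c:nbu}
The following hold.
\begin{enumerate}
\item[(i)] $\dot a_n\geq a_n(c-a_n)$ for $n\geq1$.
\item[(ii)] The sequence $(1/a_n-1)/n$ is nondecreasing. In particular, for $n\geq1$,
\[
nd_n\geq a_{n+1}(1-a_n),\qquad d_{n-1}\geq\tau h_n,\qquad H_n\geq na_n,\qquad\alpha\leq\frac1{1+t}.
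\]
\item[(iii)] $B_{n+1}\leq\hat Br^na_n$ for $n\geq0$.
\end{enumerate}
\end{cly}
\begin{proof}
Write $a_s=\Eb[\xi^s]$ for real $s>0$. In terms of $\xi$, Lemma \ref{l:nbu} says that
\begin{equation}\label{e:ode}
-\frac{\d a_s}{\d s}=\Eb[\xi^s\log(1/\xi)]\geq\kappa a_s\frac{\cosh s\kappa-a_s}{\sinh s\kappa}.
\end{equation}

(i) Lemma \ref{l:flow} gives $\xi'\leq\xi^p$. Letting $p\downarrow1$ yields $\dot a_n\geq\frac{n\sigma}\kappa\Eb[\xi^n\log(1/\xi)]$. Now use \eqref{e:ode} together with $n\sigma\coth n\kappa\geq c$ and $n\sigma\leq\sinh n\kappa$.

(ii) The right side of \eqref{e:ode} is at least $a_s(1-a_s)/s$, which gives the monotonicity. Thus $1/a_{n+1}-1/a_n\geq(1/a_n-1)/n\geq\tau$. This and $d_0=\tau h_1$ give the first, second and fourth inequalities. For the third, put $\zeta=(1/a_n-1)/n$. Then $a_j\geq1/(1+j\zeta)$ for $j\leq n$, and telescoping gives $H_n\geq n/(1+n\zeta)=na_n$.

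(iii) By \eqref{e:ode}, $C_s:=(1/a_s-\cosh s\kappa)/\sinh s\kappa$ is nondecreasing in $s$. Hence, for $j\geq1$,
\[
1/a_j-r/a_{j-1}\geq r^{1-j}\sigma(1+C_1)=r^{1-j}/\hat B .
\]
Equivalently, $h_j\leq\hat B(r^{j-1}a_{j-1}-r^ja_j)$. Sum this over $j>n$.
\end{proof}

\begin{lem}\label{l:b}
We have
\begin{equation}\label{e:b}
\frac a{1+a}\leq a-\frac{a^2}{1+\alpha}\leq b\leq b_1:=a\,\frac{3+3t+2t^2}{6+2t},
\qquad\frac1{1+a}\leq\tau B\leq1,\qquad R\geq\frac{1+a}{2a}.
\end{equation}
\end{lem}
\begin{proof}
Write $b=at+\tilde b$ with $\tilde b=\sum_na_{n+1}d_n$. Then
\[
a^2=\sum_n(a_n+a_{n+1})d_n=2\tilde b+G_1\qquad\text{and}\qquad a^2\leq(1+1/\alpha)\tilde b .
\]
The inequality, with $\alpha\geq a$, gives the lower bounds on $b$. By Corollary \ref{c:nbu}(ii) and $d_n\leq at$,
\[
G_1\geq\tau\sum_na_na_{n+1}d_n=\frac\tau3\Bigl(a^3-\sum_nd_n^3\Bigr)\geq\frac\tau3(a^3-atG_1).
\]
So $G_1\geq a^2t/(3+t^2)\geq a^2t/(3+t)$, which gives $b=a-\frac12a^2-\frac12G_1\leq b_1$. The bounds on $\tau B$ follow from $a_n\geq a^n$ and $\tau h_n\leq d_{n-1}$. Finally, $1/R=1-b/B\leq1-t/(1+a)$.
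\end{proof}

\begin{lem}\label{l:L}
With $\chi:=\max(\frac67,1-\frac{2t}7)$, we have $\tau RL\geq\chi\,a^2t(1+t)/12$.
\end{lem}
\begin{proof}
Since $\sum_{n\leq j}a_n^2\geq aH_j\geq aja_j$, we have $L\geq a\sum_jja_jd_j^2$. Fix $j$ and let $s=a_{j+1}/a_j\in[a,1)$. From $j\geq1$ and Corollary \ref{c:nbu}(ii), $jd_j\geq a_j(1-a_j)\max(s,1-s)$.

We claim that $3\max(s,1-s)/(1+s+s^2)\geq\chi$. If $s<1/2$, the left side is at least $6/7$, and $\chi=6/7$ because $t>1/2$. If $s\geq1/2$, the left side equals $1-\frac{(1-s)^2}{1+s+s^2}\geq1-\frac27(1-s)\geq\chi$. Consequently
\[
ja_jd_j^2\geq\chi(1-a_j)\int_{a_{j+1}}^{a_j}x^2\,\d x\geq\chi\int_{a_{j+1}}^{a_j}\Bigl(x^2-\frac{2x^3}{1+a}\Bigr)\d x .
\]
The last step holds because the mean of $x$ under the weight $x^2$ is at least $(a_j+a_{j+1})/2\geq(1+a)a_j/2$. Summing over $j$ gives $L\geq\chi a^4(1+t)/(6(1+a))$. Now use $R\geq(1+a)/(2a)$.
\end{proof}

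\section{The proof of Proposition \ref{p:hard}}\label{s:hard}

Throughout this section we assume \eqref{e:F}. Set
\[
\omega=\frac{\gamma_1}{a_2}=\frac{2R-1/a}\alpha-1,\qquad\varepsilon=1-\tau B\in[0,\tfrac12],\qquad g=\frac{1-r}t,\qquad\theta=\frac{t(1+2t)}3 ,
\]
and $P=1+t+t^2$, $Q=2+2t+t^2$. Note that $1-\theta=a(3+2t)/3$. Since $(1-r)(R-\alpha)\geq0$, condition \eqref{e:F} implies
\begin{equation}\label{e:omup}
\omega\leq(R-1)(1+\alpha)\leq2(R-1).
\end{equation}

The argument has four steps. We first show that \eqref{e:F} forces $\lambda$ to be close to $1$ on the scale $t$. We then derive a lower bound for $\Gamma$, estimate the terms in it that carry the factor $c-1$, and finally estimate the terms that carry the factor $\varepsilon$. Every polynomial inequality below is for $t\in(0,1)$.

For $x\in(0,1]$ define
\[
b(x)=a-\frac{a^2}{1+x},\qquad R(x)=\frac B{B-b(x)},\qquad m(x)=\frac{2R(x)-1/a}x .
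\]
Let $\alpha_0=1/(1+t)\geq\alpha$ and $b_0=b(\alpha_0)=aP/(2+t)$. By Lemma \ref{l:b}, $R\geq R(\alpha)$.

\begin{lem}\label{l:g}
We have $1+\omega\geq m(\alpha)\geq m(\alpha_0)$ and
\begin{equation}\label{e:omlow}
\frac B2\bigl(m(\alpha_0)-1\bigr)\geq\frac1Q+t\varepsilon\Bigl(1+\frac{(1+t)P^2}{aQ^2}\Bigr).
\end{equation}
In particular $\omega>0$. Moreover,
\begin{equation}\label{e:g}
g\leq\bar g:=\frac{1+5t}{6+14t}.
\end{equation}
\end{lem}
\begin{proof}
Let $N_0=(2a-1)B+at$. This is affine in $B$ and positive at $B=0$ and at $B=a/t$, so $N_0>0$. Hence
\[
m(x)=\frac{N_0+a^2+N_0/x}{a\bigl((B-a)(1+x)+a^2\bigr)}
\]
is decreasing, which gives the first claim. Next, $1-\tau b_0=aQ/(2+t)$, and so
\[
R(\alpha_0)=1+\frac{\tau b_0}{1-\tau b_0-\varepsilon}\geq\frac{2+t}{aQ}+\frac{tP(2+t)}{a^2Q^2}\,\varepsilon .
\]
The left side of \eqref{e:omlow} equals $(1+t)b_0R(\alpha_0)-t(1-\varepsilon)$. Since $(1+t)P-tQ=1$, we obtain \eqref{e:omlow}.

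Condition \eqref{e:F} reads $(2R-1/a)/\alpha\leq rR+\alpha(R-r)$. It remains true when $R$ is lowered to $R(\alpha)$, because $2/\alpha>r+\alpha$. The left side is then $m(\alpha)$, which is decreasing in $\alpha$, while the right side is increasing. We may therefore replace $\alpha$ by $\alpha_0$. With $w=ag$, this gives
\[
R(\alpha_0)\leq\frac{3+t+w}{a(3+2t)+w(1+t)},\qquad\text{that is,}\qquad\frac{b_0}B\leq\frac{t(2+2t-w)}{3+t+w}.
\]
By Corollary \ref{c:nbu}(iii), $B\leq\hat B=a/(t(1+w))$. Hence $P(1+w)(3+t+w)\leq(2+t)(2+2t-w)$. Dropping the term $Pw^2$, we get
\[
g\leq\frac{1+3t+t^2}{6+6t+5t^2+t^3}.
\]
This is at most $\bar g$, since cross-multiplying leaves $t(4-13t+12t^2+5t^3)>0$.
\end{proof}

Let $B^*=\sum_nna_na_{n+1}=\sum_{n\geq2}B_n$ and $E=2(c-1)(B_2+B^*)$.

\begin{lem}\label{l:key}
With $f:=a-\omega(B_2+h_2/2)$, we have
\[
\Gamma\geq\tau RL-(c-1)B_2-\frac\omega2E+\varepsilon\Bigl(\frac\omega2B-b+\min(f,0)\Bigr).
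\]
\end{lem}
\begin{proof}
Put $\gamma_n^*=\gamma_n-\omega a_{n+1}=\Eb[\xi^{n-1}(2R\xi-1-(1+\omega)\xi^2)]$. We have $\gamma_1^*=0$. By \eqref{e:omup} and Lemma \ref{l:sign} with $x_1=1$, all $\gamma_n^*$ are nonnegative. Let $J=\sum_nnd_n^2$. Summation by parts gives $\sum_nna_nd_n=\frac12(A+J)$. Hence \eqref{e:Gam}, the second identity in \eqref{e:ID} and Corollary \ref{c:nbu}(i) yield
\begin{equation}\label{e:k1}
\Gamma\geq\sum_n\gamma_n^*a_n(c-a_n)+\frac\omega2(A+J)-\omega(c-1)B^*-(c-1)B-b .
\end{equation}

Let $\varepsilon_j=d_{j-1}-\tau h_j$. These numbers are nonnegative, $\varepsilon_1=0$ and $\sum_j\varepsilon_j=\varepsilon$. We decompose
\[
c-a_n=(c-1)+\tau H_n+\sum_{j\leq n}\varepsilon_j
\]
and sum each part against $\gamma_n^*a_n=2Ra_n^2-h_n-(1+\omega)h_{n+1}$. First, $\sum_n\gamma_n^*a_n=a-\omega B_2$. For the second part we use
\[
\sum_n(h_n+h_{n+1})H_n=B^2,\qquad2\sum_nh_{n+1}H_n=B^2-\sum_nh_n^2,\qquad2\sum_na_n^2H_n=2AB-A^2+L .
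\]
The last of these follows from $H_n=B-B_{n+1}$ and $2B_{n+1}=a_n^2+2\sum_{j>n}a_j^2-G_n$. Together they give
\[
\sum_n\gamma_n^*a_nH_n=Bb+RL-\frac\omega2\Bigl(B^2-\sum_nh_n^2\Bigr).
\]
Since $\tau B=1-\varepsilon$, inequality \eqref{e:k1} becomes
\begin{equation}\label{e:k2}
\Gamma\geq\tau RL-(c-1)B_2-\frac\omega2E-\varepsilon b+\sum_j\varepsilon_j\sum_{n\geq j}\gamma_n^*a_n+\frac\omega2\Bigl[\varepsilon B-b+J+\tau\sum_nh_n^2\Bigr].
\end{equation}
Now $b=\sum_na_nd_{n-1}$ and $\tau h_n^2=h_n(d_{n-1}-\varepsilon_n)$. So
\[
\tau\sum_nh_n^2-b=-\sum_na_{n+1}(1-a_n)d_n-\sum_nh_n\varepsilon_n\geq-J-\sum_nh_n\varepsilon_n ,
\]
by Corollary \ref{c:nbu}(ii). As $\omega>0$, the last two terms of \eqref{e:k2} add up to at least $\frac\omega2\varepsilon B+\sum_{j\geq2}\varepsilon_jf_j$, where
\[
f_j=\sum_{n\geq j}\gamma_n^*a_n-\frac\omega2h_j .
\]

We have $f_2=f$, $f_j\to0$ and
\[
f_j-f_{j+1}=a_j\,\Eb\bigl[\xi^{j-1}\bigl(2R\xi-(1+\tfrac\omega2)(1+\xi^2)\bigr)\bigr].
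\]
By \eqref{e:omup} and Lemma \ref{l:sign}, once these differences are nonnegative they remain so. Hence $f_j\geq\min(f,0)$ for all $j\geq2$, and the lemma follows.
\end{proof}

\begin{lem}\label{l:err}
We have $E\leq\theta B\varepsilon$ and
\[
\tau RL-(c-1)B_2>a^2t\max\Bigl(\frac{1+t}{21},\frac7{100}\Bigr).
\]
\end{lem}
\begin{proof}
Write $\eta=1-r=gt$ and $w=ag$, so that $2(c-1)=\eta^2/r$ and $\hat B=a/(t(1+w))$. Corollary \ref{c:nbu}(iii) and the Cauchy-Schwarz inequality give
\[
B_2\leq\hat Bra,\qquad B^*\leq\hat B\sum_nr^na_n\leq\hat Br\sqrt{\frac A{\eta(2-\eta)}} .
\]
Also $A\leq2a\hat B/(1+a)$ by \eqref{e:b}. Let $\hat\varepsilon=1-\tau\hat B=w/(1+w)$. Since $\hat\varepsilon\leq\varepsilon\leq\frac12$, we have $B\varepsilon=\varepsilon(1-\varepsilon)/\tau\geq\hat B\hat\varepsilon$. Therefore
\begin{equation}\label{e:E}
\frac E{tB\varepsilon}\leq g(1+ag)\,t+\sqrt{\frac{2g(1+ag)}{(2-t)(2-\eta)}},
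\qquad\frac{(c-1)B_2}{a^2t}\leq\frac{g^2}{2(1+ag)}.
\end{equation}
Both bounds increase with $g$, and $\eta\leq t/3$ by \eqref{e:g}.

Let $M=\bar g(1+a\bar g)=(7+53t+85t^2-25t^3)/(6+14t)^2$. Expanding,
\begin{align*}
(6+14t)^2(1-3M)&=15+9t-59t^2+75t^3,\\
(6+14t)^2\bigl[(2-t)(6-t)(1+t)^2-54M\bigr]&=(54-270t+342t^2)+t^3(3766-1560t-1008t^2+196t^3).
\end{align*}
The first is positive because $59t^2\leq12t+75t^3$. The second is positive because the quadratic has negative discriminant and $3766>1560+1008$. So the first bound in \eqref{e:E} is at most $t/3+(1+t)/3=\theta/t$.

The second bound in \eqref{e:E} is at most $C:=(1+5t)^2/(2N)$, where $N=42+206t+222t^2-70t^3>0$. Expanding again,
\begin{align*}
42N\Bigl[\frac{1+t}{14}-C-\frac{1+t}{21}\Bigr]&=21+38t-97t^2+152t^3-70t^4,\\
2100N\Bigl[\frac{(1+t)(7-2t)}{84}-C-\frac7{100}\Bigr]&=126+518t+3616t^2+15490t^3-19850t^4+3500t^5 .
\end{align*}
The first is at least $21+t(38-97t+82t^2)>0$. The second is at least $t^3(19750-19850t+3500t^2)>0$. The two lower bounds for $\chi$ in Lemma \ref{l:L} complete the proof.
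\end{proof}

Define
\[
\Delta_1=b-(1-\theta)\frac\omega2B,\qquad
\Delta_2=\Delta_1-f=b-a+\frac\omega2\bigl[(1+\theta)B-2a+a^2\alpha\bigr].
\]

\begin{lem}\label{l:D1}
We have $\varepsilon\Delta_1\leq a^2t(1+t)/21$.
\end{lem}
\begin{proof}
Regard $\Delta_1$ as a function of $b$, with $a,\alpha,B$ fixed and $R=B/(B-b)$. Its derivative is $1-(1-\theta)R^2/\alpha$. For $b\geq a/(1+a)$ this is nonpositive, since then $R^2\geq(1+a)^2/(4a^2)\geq1/a$, while $1-\theta\geq a$. We may thus lower $b$ to $b(\alpha)$. Using $b(\alpha)\leq b_0$ and Lemma \ref{l:g}, we obtain $\Delta_1\leq K_0-K_1\varepsilon$, where
\begin{align*}
K_0&=b_0-\frac{1-\theta}Q=at\,\frac{5+13t+9t^2+3t^3}{3(4+6t+4t^2+t^3)}\leq at\,\frac{10(1+2t)}{3(8+7t)},\\
K_1&=(1-\theta)t\Bigl(1+\frac{(1+t)P^2}{aQ^2}\Bigr)=t\,\frac{15+31t+29t^2+13t^3+2t^4}{3Q^2}\geq\frac{6t}5 .
\end{align*}
After cross-multiplying, these two inequalities become $t(1-t)^3\geq0$ and $3+11t+t^2-7t^3-8t^4\geq0$. Hence
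\[
\varepsilon\Delta_1\leq\frac{K_0^2}{4K_1}\leq a^2t\,\frac{125(1+2t)^2}{54(8+7t)^2}.
\]
It remains to note that
\[
18(1+t)(8+7t)^2-875(1+2t)^2=882\,t\bigl(t-\tfrac23\bigr)^2+(277-724t+574t^2)>0 .\qedhere
\]
\end{proof}

\begin{lem}\label{l:D2}
We have $\varepsilon\Delta_2\leq7a^2t/100$.
\end{lem}
\begin{proof}
If the square bracket in the definition of $\Delta_2$ is nonpositive, then $\Delta_2\leq b-a\leq0$. Otherwise \eqref{e:omup}, $\alpha\leq\alpha_0$ and $b\leq b_1\leq a<B$ give
\[
\Delta_2\leq b_1-a+\frac{2+t}{2(1+t)}\cdot\frac{b_1}{B-b_1}\Bigl[(1+\theta)B-\frac{a(1+3t)}{1+t}\Bigr].
\]
Put $x=\varepsilon/a$, $U=3+3t+2t^2$ and $V=6+5t+2t^2$. Substituting $B=a(1-ax)/t$, this becomes
\[
\frac{\Delta_2}{at}\leq K_2-\frac{K_3x}{1-K_4x},
\]
where $1-K_4x>0$ and
\begin{gather*}
tK_2=\frac{(2+t)(3+4t-2t^2)U}{6(1+t)^2V}-\frac{(1-t)(3+2t)}{6+2t},\\
K_3=\frac{(2+t)(9+48t+39t^2+16t^3+4t^4)U}{6(1+t)^2V^2},\qquad K_4=\frac{6+2t}V .
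\end{gather*}
Let $\bar K_2=\frac13(1+\frac t5)$, $\bar K_3=\frac14+\frac{2t}5$ and $\bar K_4=1-\frac t2$. Then $K_2\leq\bar K_2$, $K_3\geq\bar K_3$ and $K_4\geq\bar K_4$, because
\begin{align*}
30t(3+t)(1+t)^2V\,(\bar K_2-K_2)&=51t^2-16t^3+17t^4+30t^5+10t^6+4t^7,\\
60(1+t)^2V^2\,(K_3-\bar K_3)&=846t+1047t^2+420t^3-297t^4-392t^5-132t^6-16t^7,\\
2V(K_4-\bar K_4)&=t^2+2t^3 .
\end{align*}
Maximising over $0\leq x<1/\bar K_4$, we get
\[
\frac{\varepsilon\Delta_2}{a^2t}\leq x\Bigl(\bar K_2-\frac{\bar K_3x}{1-\bar K_4x}\Bigr)
\leq\frac{\bar K_2^2}{\bigl(\sqrt{\bar K_3+\bar K_2\bar K_4}+\sqrt{\bar K_3}\bigr)^2}.
\]
Now $\bar K_3\geq\frac14(1+\frac t5)^2$ and $\bar K_3+\bar K_2\bar K_4=\frac7{12}+\frac{3t}{10}-\frac{t^2}{30}\geq\frac7{12}(1+\frac t5)^2$. The right side is therefore at most
\[
\frac{1/9}{(\sqrt{7/12}+1/2)^2}=\frac56-\sqrt{\frac7{12}}<\frac7{100}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hard}]
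Lemma \ref{l:key} and the bound $E\leq\theta B\varepsilon$ give
\[
\Gamma\geq\tau RL-(c-1)B_2-\varepsilon\max(\Delta_1,\Delta_2).
\]
By Lemmas \ref{l:err}, \ref{l:D1} and \ref{l:D2}, the right side is strictly positive.
\end{proof}

\end{document}
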